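\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{rema}[lemm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rp}{\mathcal{R}^{\perp}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{center}
{\LARGE\textbf{Global solutions of the critical}}\\[2mm]
{\LARGE\textbf{quasi-geostrophic equation}}\\[2mm]
{\LARGE\textbf{for arbitrary data in $\dot B^0_{\infty,\infty}$}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{R\'esum\'e}

\bigskip

Pour l'\'equation quasi-g\'eostrophique critique dans le plan, toute
donn\'ee de $\dot B^0_{\infty,\infty}$, le plus grand des espaces
critiques, engendre une solution globale, classique pour $t>0$. On ne
suppose ni petitesse, ni d\'ecroissance, ni sym\'etrie. La norme de la
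solution reste major\'ee par un polyn\^ome de celle de la donn\'ee.

\bigskip

\textbf{Abstract}

\bigskip

For the critical quasi-geostrophic equation in the plane, every datum in
$\dot B^0_{\infty,\infty}$, the largest critical space, generates a global
solution which is classical for $t>0$. No smallness, decay or symmetry is
assumed. The norm of the solution remains bounded by a polynomial of the
norm of the datum.

\section{Introduction}

\subsection{The critical quasi-geostrophic equation}

The surface quasi-geostrophic equation governs the temperature
$\theta(t,x)\in\R$ at the boundary of a rapidly rotating stratified fluid.
With critical dissipation, and for $x\in\R^2$, it reads
\begin{equation*}
(SQG)\ \left\{\begin{array}{l}
\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0\\
u=\Rp\theta=\nabla^\perp\Lambda^{-1}\theta\\
\theta_{|t=0}=\theta_0\,.
\end{array}\right.
\end{equation*}
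The velocity $u$ is divergence free, and $\Lambda=(-\Delta)^{1/2}$ is given by
\begin{equation}\label{lambda}
\Lambda f(x)=\frac1{2\pi}\,\mathrm{p.v.}\int_{\R^2}\frac{f(x)-f(x-z)}{|z|^3}\,dz\,.
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$. The operators
$\Delta_j$ are the homogeneous dyadic blocks, and $P_r$ is the smooth
cut-off to frequencies $|\xi|\lesssim1/r$. They are defined in
Section~\ref{spaces}.

\subsection{Solutions of finite energy}

The $L^p$ norms of a smooth decaying solution do not increase. Since $u$ is
orthogonal to $\nabla\Lambda^{-1}\theta$, the same is true of the
Hamiltonian:
$$
\frac12\frac{d}{dt}\|\Lambda^{-1/2}\theta\|_2^2+\|\theta\|_2^2=0\,.
$$
These bounds give the weak solutions of Resnick~\cite{res}, for
$\theta_0\in L^2$, and of Marchand~\cite{mar}, for
$\theta_0\in\dot H^{-1/2}$. Global regularity was proved by Kiselev, Nazarov
and Volberg~\cite{knv} and by Caffarelli and Vasseur~\cite{cv}. We shall use
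it in the following form, where $H^\infty=\bigcap_mH^m(\R^2)$.

\begin{theo}[H. Dong, D. Du \cite{dd}]\label{thregular}
If $\theta_0\in H^\infty$, then $(SQG)$ has a unique global solution which
belongs to $C^1([0,\infty),H^m)$ for every $m$.
\end{theo}

We call these solutions \textbf{regular}.

\subsection{The equation for functions which do not decay}\label{meaning}

The solutions below may grow logarithmically at infinity.
Formula~(\ref{lambda}) still makes sense for them, but $\Rp\theta$ is
defined only up to a constant vector. This reflects the invariance of the
transport equation under the change of frame
\begin{equation}\label{galileo}
(\theta,u)\longmapsto\big(\theta(t,x+X(t)),\ u(t,x+X(t))-X'(t)\big)\,.
\end{equation}
By a \textbf{classical solution} with datum $\theta_0$ we mean a pair
$(\theta,u)$, defined on $(0,\infty)\times\R^2$, such that:
\begin{itemize}
\item $\theta$ is $C^1$; the functions $\theta$, $u$ and all their space
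derivatives are continuous; $\theta(t)$ and $u(t)$ are $O(\log|x|)$ at
infinity;
\item $\Delta_ju=\Rp\Delta_j\theta$ for all $j\in\mathbb Z$, and the first
line of $(SQG)$ holds at every point;
\item $\theta(t)\to\theta_0$ in $\mathcal S'$ as $t\to0$.
\end{itemize}
Given $\theta$, the growth condition and the relations
$\Delta_ju=\Rp\Delta_j\theta$ determine $u$ up to a function of $t$.

\subsection{Critical spaces}

If $\theta$ is a solution, so is $\theta(\lambda t,\lambda(x-x_0))$. A
Banach space continuously embedded in $\mathcal S'$, or in $\mathcal S'$
modulo constants, is called critical if its norm is invariant under
translations and under $f\mapsto f(\lambda\,\cdot)$. For $2\le p<\infty$,
the spaces
$$
\dot H^1\hookrightarrow\dot B^{2/p}_{p,\infty}\hookrightarrow BMO
\hookrightarrow\dot B^0_{\infty,\infty}\,,\qquad
\dot B^0_{\infty,1}\hookrightarrow L^\infty\hookrightarrow BMO
$$
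are critical. Every critical space is contained in
$$
\B=\dot B^0_{\infty,\infty}\,,\qquad
\|f\|_\B=\sup_{j\in\mathbb Z}\|\Delta_jf\|_\infty\,.
$$

Large data have been treated in $H^1$ by Dong and Du~\cite{dd}, in
$\dot B^0_{\infty,1}$ by Abidi and Hmidi~\cite{ah}, in spaces
$B^{2/p}_{p,q}$ by Dong and Li~\cite{dl}, and in the closure of the Schwartz
class in $B^0_{\infty,q}$ by Wang and Zhang~\cite{wz}; see also
Iwabuchi~\cite{iwa}. In these results the high frequencies of the datum are
small, so that a local theory is available to start the solution.

The question addressed here is whether the equation can be solved for
\emph{every} datum in $\B$, with bounds depending on $\|\theta_0\|_\B$
alone. There are two obstacles.
\begin{itemize}
\item The blocks $\Delta_j\theta_0$ may all be large. Then no rescaling and
no shortening of the time interval makes the problem perturbative.
\item The norm of $\B$ controls none of the monotone quantities above. An
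element of $\B$ need not be a function, even locally, and its Hamiltonian is
in general infinite.
\end{itemize}
For the three-dimensional Navier--Stokes equations, the corresponding
estimate in the largest critical space is false even for small data, by a
theorem of Bourgain and Pavlovi\'c~\cite{bp}.

\subsection{The solutions of Albritton and Bradshaw}

Several works deal with data of infinite energy. Marchand and
Lemari\'e-Rieusset~\cite{ml} assume that $\theta_0$ and its Riesz transforms
are small in $L^\infty$. Lazar~\cite{laz} constructs weak solutions for
bounded data which lie in $\Lambda^s(H^s_{\mathrm{uloc}})$. Stronger
dissipation is considered in~\cite{aack}. The result closest to ours is the
following.

\begin{theo}[D. Albritton, Z. Bradshaw \cite{ab}]\label{thab}
Let $\theta_0$ be invariant under the rotation of angle $2\pi/m$, for some
integer $m\ge2$.

(i) If $\theta_0\in L^\infty$, there is a global bounded solution, smooth
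for $t>0$, such that
$t^k\|\nabla^k\theta(t)\|_\infty\le C(k,\|\theta_0\|_\infty)$.

(ii) If $\sup_{R\ge1}R^{-2}\int_{B(0,R)}|\theta_0|^p<\infty$ for some $p>2$,
there is a global solution in the sense of distributions.
\end{theo}

Part (i) rests on the maximum principle, and part (ii) on local $L^p$
estimates. Albritton and Bradshaw ask whether their work can be extended by
exploiting the Hamiltonian. This quantity will play a central role below.

\section{Study of $(SQG)$ for $\theta_0\in\dot B^0_{\infty,\infty}$}

\subsection{Main result}

\begin{theo}\label{main}
Let $\theta_0\in\dot B^0_{\infty,\infty}(\R^2)$ and
$A=\max(1,\|\theta_0\|_\B)$. Then $(SQG)$ has a global classical solution
$(\theta,u)$ with datum $\theta_0$ such that, for all $t>0$ and $k\ge1$,
\begin{gather}
\|\theta(t)\|_\B\le CA^4\,,\label{mainbound}\\
\|\nabla^k\theta(t)\|_\infty+\|\nabla^ku(t)\|_\infty\le
\exp\big(C(k)A^4\big)\,t^{-k}\,.\label{derivbound}
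\end{gather}
The constant $C$ is absolute, and $C(k)$ depends only on $k$. If
$\theta_0\in H^\infty$, these estimates hold for the regular solution.
\end{theo}

The estimates are proved for regular solutions in Sections~\ref{apriori}
and~\ref{derivatives}. The solution is constructed in
Section~\ref{construction}.

\begin{rema}\rm\
\begin{itemize}
\item To our knowledge, existence was not known for general large data in
$\B$, or in $BMO$, even for a short time. The estimates also seem to be new
for Schwartz data, since they involve no Lebesgue norm of $\theta_0$.
\item Although $\theta_0$ is only a distribution, the equation holds down to
$t=0$. For $\phi\in\mathcal S$,
\begin{equation}\label{weakform}
\langle\theta(t),\phi\rangle=\langle\theta_0,\phi\rangle
+\int_0^t\!\!\int\theta\,(u\cdot\nabla\phi-\Lambda\phi)\,dx\,d\tau\,,
\end{equation}
and the integral converges absolutely.
\item We do not claim uniqueness. The space $\B$ contains large homogeneous
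data, for which a scenario of non-uniqueness is proposed in~\cite{ab}.
\end{itemize}
\end{rema}

\subsection{The a priori estimate}\label{apriori}

In this section $\theta$ is a regular solution, and $C$ denotes absolute
constants. We prove~(\ref{mainbound}) by continuity, starting from the
assumption
\begin{equation}\label{boot}
\|\theta(t)\|_\B\le K\qquad\mbox{for }0\le t\le T\,,
\end{equation}
where $K\ge A$. There are three steps.
\begin{enumerate}
\item Given $t$, we cut the datum at a length $\ell\sim At$. The smooth part
generates a solution $w$ which is controlled up to time $t$.
\item The remainder $\theta-w$ has a small Hamiltonian per unit area. A
local energy estimate shows that its blocks are a small fraction of $K$ at
lengths much larger than $A^3t$. It is essential that this length does not
depend on $K$.
\item This information strengthens the dissipation at the points where an
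increment of $\theta$ is maximal. We deduce a self-similar modulus of
continuity, which allows us to replace $K$ by $K/2$ in~(\ref{boot}).
\end{enumerate}
Splitting a critical datum and applying an energy estimate to one of the
pieces is the method of Calder\'on~\cite{cal}. It was used for the planar
Navier--Stokes equations in~\cite{gp,ger}, and for $(SQG)$, with $L^p$
estimates, in~\cite{ab}. Uniformly local energy estimates go back to
Lemari\'e-Rieusset~\cite{lem}. The third step uses the method of~\cite{knv}.
Time-dependent moduli, and the absorption of the singular part of the
velocity by the dissipation, appear in Kiselev~\cite{kis}; see also
Constantin and Vicol~\cite{cvi}.

\bigskip

We begin with the smooth part.

\begin{prop}\label{propsmooth}
There is an absolute constant $c_1\in(0,1]$ with the following property. Let
$\ell>0$, let $w$ be the regular solution with datum $P_\ell\theta_0$, and
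let $u_w=\Rp w$. Then, on the time interval $[0,c_1\ell/A]$,
\begin{gather}
\|\Delta_jw\|_\infty\le CA\min\big(1,(2^j\ell)^{-2}\big)\,,\label{wblocks}\\
|w(x)-w(x')|+|u_w(x)-u_w(x')|\le CA\log\Big(1+\frac{|x-x'|}{\ell}\Big)\,.
\label{wlog}
\end{gather}
In particular $\|\nabla u_w\|_\infty\le CA/\ell$.
\end{prop}

\textsc{Proof:} Write $[f]_\sigma=\sup_j2^{j\sigma}\|\Delta_jf\|_\infty$ and
$N=\ell^{1/2}[w]_{1/2}+\ell^2[w]_2$. Then $N(0)\le CA$ and
$\sum_l2^l\|\Delta_lw\|_\infty\le CN/\ell$. Lemma~\ref{lemblocks} of the
appendix, with $\sigma=1/2$ and $\sigma=2$, gives
$$
N(t)\le CA+\frac C\ell\int_0^tN(\tau)^2\,d\tau\,.
$$
Hence $N\le CA$ on $[0,c_1\ell/A]$ if $c_1$ is small. On this interval the
same lemma gives
$\frac d{dt}\|\Delta_jw\|_\infty\le C[w]_{1/2}^2\le CA^2/\ell$, so that
$\|\Delta_jw\|_\infty\le CA$. This proves~(\ref{wblocks}). By Bernstein's
inequality, the left side of~(\ref{wlog}) is at most
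$C\sum_j\min(1,2^j|x-x'|)\|\Delta_jw\|_\infty$, and~(\ref{wlog}) follows.
$\blacksquare$

\bigskip

The energy estimate for $\theta-w$ leads to the next proposition. Its proof
is postponed to the end of the section.

\begin{prop}\label{proplow}
There is an absolute constant $C_1\ge1$ such that~(\ref{boot}) implies
$$
\|\Delta_j\theta(t)\|_\infty\le C_1\Big(A+K\,(2^jA^3t)^{1/2}\Big)
\qquad\mbox{for }j\in\mathbb Z,\ 0<t\le T\,.
$$
\end{prop}

Granting this, we carry out the third step.

\begin{prop}\label{propmod}
There is an absolute constant $C_0\ge2$ such that, if~(\ref{boot}) holds
with $K=C_0A^4$, then for $0<t\le T$
$$
\|\theta(t)\|_\B\le K/2\qquad\mbox{and}\qquad
[\theta(t)]_{1/2}\le e^{CA^4}\,t^{-1/2}\,.
$$
\end{prop}

\textsc{Proof:} We shall choose $\gamma\in(0,1]$, then $\epsilon\in(0,1]$,
then $C_0$. The constants $C_2,C_3,C_4,M_0\ge1$ below are absolute and do
not depend on these choices.

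\medskip

\textit{Increments of the low frequencies.} For $0<t\le T$ and $x\ne y$, put
$d=|x-y|$, $s=d/t$ and
$$
J(r)=|P_r\theta(t,x)-P_r\theta(t,y)|+|P_ru(t,x)-P_ru(t,y)|\,.
$$
By Bernstein's inequality,
\begin{equation}\label{Jblocks}
J(r)\le C\sum_{2^j<4/r}\min(1,2^jd)\,\|\Delta_j\theta(t)\|_\infty\,.
\end{equation}
Set $L=A^3/\epsilon^2$. Proposition~\ref{proplow} and~(\ref{Jblocks}) give
\begin{equation}\label{Jlarge}
J(Lt)\le C_2\big(A\log(2+s/L)+\epsilon K\big)\,.
\end{equation}

\textit{The modulus.} Let $\Gamma=4C_2A$ and $H=4C_2\epsilon K$. Given
$\gamma$ and $\epsilon$, we take $C_0$ so large that, for every $A\ge1$,
\begin{equation}\label{choiceK}
H\ge L\Gamma/\gamma\qquad\mbox{and}\qquad
\epsilon K\ge A\log(2\Gamma^2/\gamma^2)\,.
\end{equation}
In particular $H\ge L\ge1$ and $\epsilon K\ge A$. Let $m(s)=\log(1+\sqrt s)$
and
$$
\omega(s)=\gamma\,m(s/s_0)+\Gamma\,m(s/s_1)\,,
$$
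where $s_0$ is defined by $\gamma\,m(\gamma/s_0)=H$, and
$s_1=L\Gamma^2/\gamma^2$. The function $\omega$ is increasing, concave and
unbounded, with $\omega(0)=0$ and $\omega'(0)=+\infty$. Since
$2sm'(s)\le\min(1,\sqrt s,m(s))$, we have
\begin{equation}\label{om1}
s\omega'(s)\le\min\big(\omega(s)/2,\Gamma\big)\ \mbox{ for all }s>0\,,\qquad
s\omega'(s)\le\gamma\ \mbox{ for }s\le L\,.
\end{equation}
The first inequality implies
\begin{equation}\label{om2}
\omega(\lambda s)\le\lambda^{1/2}\omega(s)\qquad\mbox{for }\lambda\ge1\,,
\end{equation}
and the second implies
\begin{equation}\label{om3}
\omega(L)\le\omega(\gamma)+\gamma\log(L/\gamma)\le H+\gamma+L\le3H\,.
\end{equation}
For $s\ge\gamma$ we have $\omega(s)\ge H+\frac\Gamma2\log(1+s/s_1)$. As
$2+s/L\le(2s_1/L)(1+s/s_1)$, the second condition in~(\ref{choiceK}) yields
\begin{equation}\label{om4}
\omega(s)\ge H\quad\mbox{and}\quad
\omega(s)\ge2C_2\big(A\log(2+s/L)+\epsilon K\big)\qquad\mbox{for }s\ge\gamma\,.
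\end{equation}
We claim that
\begin{equation}\label{claim}
\theta(t,x)-\theta(t,y)<\omega\big(|x-y|/t\big)
\qquad\mbox{for }0<t\le T,\ x\ne y\,.
\end{equation}
The kernel of $\Delta_j$ has mean zero. So, by~(\ref{om2}), at any time when
the non-strict form of~(\ref{claim}) holds,
\begin{equation}\label{modblocks}
\|\Delta_j\theta(t)\|_\infty\le C_3\,\omega(2^{-j}/t)\,.
\end{equation}

\textit{The first contact.} On $[0,T]$ the function $\theta$ is bounded and
Lipschitz, and it tends to $0$ at infinity uniformly in time. As $\omega$ is
concave and unbounded, (\ref{claim}) holds for $t\le t_0$, for some $t_0>0$.
For $t_0\le t\le T$, it holds when $|x-y|$ is small, when $|x-y|$ is large,
and in the remaining range when $|x|$ is large. If~(\ref{claim}) is false,
compactness therefore gives a first time $t$ and points $x\ne y$ at which
equality occurs.

At this time, the function $f(z)=\theta(t,x+z)-\theta(t,y+z)$ attains its
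maximum $\omega(s)$ at $z=0$. Moreover
$$
\nabla\theta(t,x)=\nabla\theta(t,y)=\frac{\omega'(s)}t\,\frac{x-y}d\,,\qquad
\partial_t\theta(t,x)-\partial_t\theta(t,y)\ge-\frac{s\,\omega'(s)}t\,.
$$
With $D=\Lambda f(0)$, the equation gives
\begin{equation}\label{contact}
D\le\frac{\omega'(s)}t\,\big(s+|u(t,x)-u(t,y)|\big)\,.
\end{equation}
Suppose that $r>0$ satisfies $J(r)\le\omega(s)/2$. Since
$J(r)=|P_rf(0)|+|\Rp P_rf(0)|$, Lemma~\ref{lemmax} gives
$$
\omega(s)\le C_4\,rD\,,\qquad|u(t,x)-u(t,y)|=|\Rp f(0)|\le C_4\,rD\,.
$$
Thus $D>0$, and~(\ref{contact}) becomes
\begin{equation}\label{contra}
1\le C_4\,\frac rt\,\omega'(s)\Big(1+\frac s{\omega(s)}\Big)\,.
\end{equation}
It remains to find such an $r$ for which~(\ref{contra}) is false.

\begin{itemize}
\item Suppose that $s\le L$. Take $r=M_0d$ with $M_0\ge4$.
By~(\ref{Jblocks}), (\ref{modblocks}) and~(\ref{om2}),
$$
J(r)\le C\omega(s)\sum_{2^jd<4/M_0}(2^jd)^{1/2}\le CM_0^{-1/2}\omega(s)\,.
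$$
We fix $M_0$ so that this is at most $\omega(s)/2$. By~(\ref{om1}),
$s\omega'(s)\le\gamma$. We also have $s^2\omega'(s)/\omega(s)\le\gamma$. For
$s\le\gamma$ this follows from $s\omega'\le\omega/2$, and for
$\gamma\le s\le L$ from $s\le H\le\omega(s)$. The right side
of~(\ref{contra}) is thus at most $2C_4M_0\gamma$.

\item Suppose that $s>L$. Take $r=Lt$. Then $J(r)\le\omega(s)/2$
by~(\ref{Jlarge}) and~(\ref{om4}). By concavity,
$L\omega'(s)\le L\omega'(L)\le\gamma$. Also
$Ls\omega'(s)/\omega(s)\le L\Gamma/H\le\gamma$. The right side
of~(\ref{contra}) is thus at most $2C_4\gamma$.
\end{itemize}
The choice $\gamma=1/(4C_4M_0)$ gives a contradiction in both cases. This
proves~(\ref{claim}).

\medskip

\textit{Conclusion.} If $2^{-j}\le Lt$, then~(\ref{modblocks})
and~(\ref{om3}) give $\|\Delta_j\theta(t)\|_\infty\le12C_2C_3\epsilon K$. If
$2^{-j}\ge Lt$, Proposition~\ref{proplow} gives
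$\|\Delta_j\theta(t)\|_\infty\le C_1(A+\epsilon K)\le2C_1\epsilon K$. With
$\epsilon=1/(24C_1C_2C_3)$, both bounds are at most $K/2$. Finally
$\omega(s)\le e^{H/\gamma}\sqrt s$, so~(\ref{modblocks}) gives the bound on
$[\theta(t)]_{1/2}$. $\blacksquare$

\bigskip

The function $t\mapsto\|\theta(t)\|_\B$ is continuous, and it is at most $A$
at $t=0$. By Proposition~\ref{propmod} it never reaches $C_0A^4$. Hence
every regular solution satisfies~(\ref{mainbound}), as well as
\begin{equation}\label{holder}
[\theta(t)]_{1/2}\le e^{CA^4}\,t^{-1/2}\qquad\mbox{for all }t>0\,.
\end{equation}

We now return to the energy estimate.

\medskip

\textsc{Proof of Proposition~\ref{proplow}:} Fix $t\in(0,T]$. Let
$\ell=At/c_1$, let $w$ be as in Proposition~\ref{propsmooth}, and put
$$
v=\theta-w\,,\qquad g=\Lambda^{-1/2}v\,,\qquad\psi=\Lambda^{-1}v\,,\qquad
u_v=\Rp v=\nabla^\perp\psi\,.
$$
Then
\begin{equation}\label{eqv}
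\partial_\tau v+\dv(u_wv+u_v\theta)+\Lambda v=0\,,\qquad
v(0)=(I-P_\ell)\theta_0\,.
\end{equation}
Since $v(0)$ has no low frequencies, this equation shows that $\psi$, and
hence $g$, belongs to $C^1([0,t],H^m)$ for all $m$. Furthermore
\begin{equation}\label{vdata}
\|g(0)\|_\infty\le CA\,\ell^{1/2}\,,\qquad
\|v(\tau)\|_\B\le CK\ \mbox{ for }0\le\tau\le t\,.
\end{equation}

Let $M\ge1$ be an absolute constant, to be chosen below, and let $R$ be the
power of $2$ such that $MKA^2\ell\le R<2MKA^2\ell$. We shall prove that
\begin{equation}\label{goal}
\|\Delta_jv(t)\|_\infty\le CA\,(2^j\ell)^{1/2}(1+2^jR)\,.
\end{equation}
This is enough. If $2^jA^3t\le1$, then $2^jR\le CK$, and the proposition
follows from~(\ref{goal}) and~(\ref{wblocks}). If $2^jA^3t>1$, it follows
from~(\ref{boot}). Rescaling space and time by $R$, we may assume that
$$
R=1\,,\qquad\mbox{so that}\qquad KA^2\ell\le1/M\,.
$$

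\textit{The local energy.} Let $X(\tau,y)$ be the flow of $u_w$. Since
$t\|\nabla u_w\|_\infty\le C$, the maps $X(\tau,\cdot)$, $\tau\le t$, are
bi-Lipschitz with an absolute constant. They also preserve area. Fix
$\varphi\in C_c^\infty(B(0,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on
$B(0,1)$. Put $\varphi_y(\tau,x)=\varphi(x-X(\tau,y))$ and
$$
E(\tau)=\sup_y\int\varphi_y\,g^2\,dx\,,\qquad
G(\tau)=\sup_y\int_0^\tau\!\!\int\varphi_y\,v^2\,dx\,d\tau'\,.
$$
Both quantities are finite, and $E$ is continuous. If
$\|g\|_\ul=\sup_x\|g\|_{L^2(B(x,1))}$, then $\|g\|_\ul^2\le E$.
By~(\ref{vdata}), $E(0)\le CA^2\ell$. Let $\delta\in(0,1]$ be a constant to
be chosen. We work on a time interval, starting at $0$, on which
\begin{equation}\label{boot2}
KE(\tau)\le\delta^3\,.
\end{equation}

Fix $y$, and write $X=X(\tau,y)$,
$$
\mu(x)=(1+|x-X|^2)^{1/2}\,,\qquad b=u_w-u_w(\tau,X)\,,\qquad
\tilde w=w-w(\tau,X)\,.
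$$
As $\dv u_v=0$, equation~(\ref{eqv}) can be written
$$
(\partial_\tau+\partial_\tau X\cdot\nabla)v+\dv F+\Lambda v=0\,,\qquad
F=bv+(v+\tilde w)u_v\,.
$$
Define the commutators $Q_0$ and $Q_1$ by
$$
\Lambda^{1/2}(\varphi_yg)=\varphi_yv+Q_0\,,\qquad
\nabla\Lambda^{-1/2}(\varphi_yg)=\varphi_y\nabla\psi+Q_1\,.
$$
Apply $\Lambda^{-1/2}$ to the equation and integrate against $\varphi_yg$.
Since $u_v\cdot\nabla\psi=0$, we obtain
\begin{equation}\label{identity}
\frac12\frac d{d\tau}\int\varphi_yg^2+\int\varphi_yv^2
=\int\varphi_y\,v\,b\cdot\nabla\psi+\int(F\cdot Q_1-vQ_0)=I_1+I_2\,.
\end{equation}

We shall use a standard kernel bound. If a symbol $p$ is smooth away from
the origin and homogeneous of degree $1/2$, then the kernels of $p(D)P_1$
and $p(D)e^{-\Lambda}$ are $O((1+|x|)^{-5/2})$. This follows from a dyadic
decomposition of the symbol.

\medskip

\textit{The term $I_1$.} We use the stress tensor of the harmonic extension,
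as in the commutator estimates of~\cite{ser}. For $x_3>0$ let
$\Psi(x,x_3)=e^{-x_3\Lambda}\psi(x)$, and let $\bar\nabla$ be the gradient
in $(x,x_3)$. The tensor
$$
\mathsf T=\bar\nabla\Psi\otimes\bar\nabla\Psi
-\tfrac12|\bar\nabla\Psi|^2\,\mathrm{Id}
$$
is divergence free, and $v=-\partial_3\Psi$ on $\{x_3=0\}$. The field
$V=((1-x_3)_+\varphi_yb,\,0)$ satisfies $|\bar\nabla V|\le CA/\ell$. By the
divergence theorem,
$$
|I_1|=\Big|\int_{x_3>0}\mathsf T:\bar\nabla V\Big|
\le\frac{CA}\ell\int_0^1\!\!\int_{B(X,2)}|\bar\nabla\Psi|^2\,dx\,dx_3\,.
$$
Now $\bar\nabla\Psi=(\nabla\Lambda^{-1/2},-\Lambda^{1/2})e^{-x_3\Lambda}g$.
By Plancherel's theorem, the restriction of $g$ to $B(X,4)$ contributes at
most $C\|g\|_{L^2(B(X,4))}^2$ to the last integral. The kernel of the
operator is $O((|x|+x_3)^{-5/2})$, so the rest of $g$ produces a field
bounded by $C\|g\|_\ul$ on the domain of integration. Hence
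\begin{equation}\label{I1}
|I_1|\le\frac{CA}\ell\,E\,.
\end{equation}

\textit{The commutators.} Both $\Lambda^{1/2}$ and $\nabla\Lambda^{-1/2}$
have the form $f\mapsto\int\kappa(z)(f(x-z)-f(x))\,dz$, with
$|\kappa(z)|\le C|z|^{-5/2}$. Thus $Q=|Q_0|+|Q_1|$ satisfies
\begin{align*}
Q(x)&\le C\int\frac{|\varphi_y(x-z)-\varphi_y(x)|}{|z|^{5/2}}\,|g(x-z)|\,dz\\
&\le C\,\mathbf 1_{B(X,4)}(x)\int_{|z|\le1}\frac{|g(x-z)|}{|z|^{3/2}}\,dz
+C\mu(x)^{-5/2}\|g\|_\ul\,.
\end{align*}
By Young's inequality, and since $\mu^{-9/4}$ is integrable,
\begin{equation}\label{Q2}
\|\mu^{11/8}Q\|_2\le CE^{1/2}\,.
\end{equation}
We also need a pointwise bound. Let $r=\delta/K\le1$. By~(\ref{vdata}),
$$
\|g\|_\infty\le\|(I-P_r)g\|_\infty+\|P_rg\|_\infty
\le C\big(Kr^{1/2}+r^{-1}E^{1/2}\big)\,.
$$
Split the integral in $z$ at $|z|=r$, and apply the Cauchy--Schwarz
inequality to the outer part. Using~(\ref{boot2}), we get
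$$
\int_{|z|\le1}\frac{|g(x-z)|}{|z|^{3/2}}\,dz
\le C\big(r^{1/2}\|g\|_\infty+r^{-1/2}E^{1/2}\big)
\le C\big(Kr+r^{-1/2}E^{1/2}\big)\le C\delta\,.
$$
As $\|g\|_\ul\le\delta$, it follows that
\begin{equation}\label{Qinf}
Q\le C\delta\,\mu^{-5/2}\,.
\end{equation}

\textit{The term $I_2$.} Put $Z=\int\mu^{-9/4}(v^2+|u_v|^2)\,dx$.
By~(\ref{wlog}) and $\ell\le1$,
$$
1+|b|+|\tilde w|\le CA\,\ell^{-1/4}\mu^{1/4}\,.
$$
We use~(\ref{Qinf}) for the term containing $vu_v$, and~(\ref{Q2}) for the
others. Since $A\ell^{1/2}\le1$, this gives
\begin{equation}\label{I2}
|I_2|\le C\delta Z+CA\,\ell^{-1/4}Z^{1/2}E^{1/2}
\le C\delta Z+\frac{CA}{\delta\ell}\,E\,.
\end{equation}

To estimate $Z$, write $u_v=\Rp(I-P_1)v+\Rp\Lambda^{1/2}P_1g$. By the kernel
bound, the second term is at most $C\|g\|_\ul$ at every point. The operator
$\Rp(I-P_1)$ is bounded on $L^2$, and its kernel decays rapidly for
$|z|\ge1$. A decomposition into unit squares shows that it is bounded on
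$L^2(\mu^{-9/4}dx)$. Hence
$$
Z\le C\int\mu^{-9/4}v^2\,dx+CE\,.
$$
For given $x$, the set $\{y':|X(\tau,y')-x|\le1\}$ has area $\pi$, and on
this set $1+|y'-y|\le C\mu(x)$. Therefore
$$
\mu(x)^{-9/4}\le C\int(1+|y'-y|)^{-9/4}\,\varphi_{y'}(\tau,x)\,dy'\,.
$$
Integrating in $x$ and in time, we find
\begin{equation}\label{Z}
\int_0^\tau Z\le CG(\tau)+C\int_0^\tau E\,.
\end{equation}

\textit{End of the proof.} Integrate~(\ref{identity}) in time,
use~(\ref{I1}), (\ref{I2}) and~(\ref{Z}), and take the supremum over $y$.
This gives
$$
E(\tau)+G(\tau)\le2E(0)+C\delta\,G(\tau)+\frac{CA}{\delta\ell}\int_0^\tau E\,,
$$
with $C$ independent of $\delta$ and $M$. Fix $\delta$ so that $C\delta\le1$.
Since $At/\ell=c_1$, Gronwall's lemma gives $E(\tau)\le C_*A^2\ell$ as long
as~(\ref{boot2}) holds, with $C_*\ge1$ independent of $M$. Now choose
$M=2C_*\delta^{-3}$. Then~(\ref{boot2}) holds strictly at $\tau=0$, and it
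implies $KE(\tau)\le\delta^3/2$. By continuity it holds on all of $[0,t]$,
and
$$
\|g(t)\|_\ul\le CA\,\ell^{1/2}\,.
$$
The kernel of $\Delta_j\Lambda^{1/2}$ is $2^{5j/2}\rho(2^jx)$ for a fixed
$\rho\in\mathcal S$. Consequently
$\|\Delta_jv\|_\infty\le C2^{j/2}(1+2^j)\|g\|_\ul$, which is~(\ref{goal})
for $R=1$. $\blacksquare$

\subsection{Estimates of the derivatives}\label{derivatives}

Let $\theta$ still be a regular solution, and let
$N_\sigma=\sup_{t>0}t^\sigma[\theta(t)]_\sigma$. By~(\ref{holder}),
$N_{1/2}\le e^{CA^4}$. As in Constantin and Wu~\cite{cw}, H\"older
regularity improves by iteration. If $\sigma>0$ and $N_\sigma<\infty$,
Lemma~\ref{lemblocks} gives
$$
\frac d{dt}\|\Delta_j\theta\|_\infty+c\,2^j\|\Delta_j\theta\|_\infty
\le C(\sigma)N_{1/2}N_\sigma\,2^j\,(2^jt)^{-\sigma-1/2}\,.
$$
Integrating between $t/2$ and $t$, we get
$$
\|\Delta_j\theta(t)\|_\infty\le C(\sigma)N_\sigma
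\Big(e^{-c2^jt/2}(2^jt)^{-\sigma}+N_{1/2}\,(2^jt)^{-\sigma-1/2}\Big)\,.
$$
Thus $N_{\sigma+1/2}\le C(\sigma)(1+N_{1/2})N_\sigma$. By induction, and
using~(\ref{mainbound}) for $2^jt\le1$, we obtain for every $k\ge1$
\begin{equation}\label{allblocks}
\|\Delta_j\theta(t)\|_\infty+\|\Delta_ju(t)\|_\infty
\le\exp\big(C(k)A^4\big)\min\big(1,(2^jt)^{-k-1}\big)\,.
\end{equation}
Multiplying by $2^{jk}$ and summing over $j$ gives~(\ref{derivbound}). It
also gives the same bound for $\nabla^{k-1}\Lambda\theta$.

\subsection{Construction of the solution}\label{construction}

Now let $\theta_0\in\B$. By Lemma~\ref{lemapprox} there are
$\theta_0^n\in H^\infty$ and constants $c_n$ such that
$\|\theta_0^n\|_\B\le CA$ and $\theta_0^n+c_n\to\theta_0$ in $\mathcal S'$.
Let $(\theta^n,u^n)$ be the regular solution with datum $\theta_0^n$.

The velocities $u^n$ need not be locally bounded uniformly in $n$, so we
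change frame as in~(\ref{galileo}). Let $X_n$ solve
$X_n'=P_1u^n(t,X_n)$, $X_n(0)=0$, and set
$$
\theta_n(t,x)=\theta^n(t,x+X_n(t))+c_n\,,\qquad
u_n(t,x)=u^n(t,x+X_n(t))-X_n'(t)\,.
$$
The pair $(\theta_n,u_n)$ solves the first line of $(SQG)$. It
satisfies~(\ref{mainbound}), (\ref{derivbound}) and~(\ref{allblocks})
uniformly in $n$. Since $P_1u_n(t,0)=0$,
\begin{equation}\label{series}
u_n(t,x)=\sum_{j\in\mathbb Z}\Big(\Rp\Delta_j\theta_n(t,x)
-P_1\Rp\Delta_j\theta_n(t,0)\Big)\,.
\end{equation}
Put $m_n(t)=P_1\theta_n(t,0)$. Summing~(\ref{allblocks}) over $j$, and using
Bernstein's inequality for $j\le0$, we get
\begin{equation}\label{loggrowth}
|u_n(t,x)|+|\theta_n(t,x)-m_n(t)|\le C(A)\log\big(2+|x|+t^{-1}\big)\,.
\end{equation}

Let $\phi\in\mathcal S$. Both $\Lambda\phi$ and $u_n\cdot\nabla\phi$ have
mean zero, and $\Lambda\phi=O((1+|x|)^{-3})$. Hence
\begin{equation}\label{equicont}
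\Big|\frac d{dt}\langle\theta_n,\phi\rangle\Big|
=\Big|\int(\theta_n-m_n)(u_n\cdot\nabla\phi-\Lambda\phi)\,dx\Big|
\le C(A,\phi)\log^2(2+t^{-1})\,.
\end{equation}
The right side is integrable near $t=0$. Taking for $\phi$ the kernel of
$P_1$, we see that $m_n$ is bounded on bounded time intervals, uniformly in
$n$.

Thus $\theta_n$, $u_n$ and all their space derivatives are uniformly bounded
on compact subsets of $(0,\infty)\times\R^2$. By the equation, so are
$\partial_t\theta_n$ and its space derivatives. By the Arzel\`a--Ascoli
theorem, a subsequence of $\theta_n$ converges locally uniformly, with all
its space derivatives, to a function $\theta$.

The bound~(\ref{loggrowth}) allows us to pass to the limit in convolutions
with Schwartz functions, and in the integral~(\ref{lambda}).
By~(\ref{allblocks}), the series~(\ref{series}) and its space derivatives
converge locally uniformly, and uniformly in $n$. Hence
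$\Lambda\theta_n\to\Lambda\theta$ and $u_n\to u$ locally uniformly, with
$\Delta_ju=\Rp\Delta_j\theta$. The limit solves the equation at every point,
and it satisfies~(\ref{mainbound}) and~(\ref{derivbound}).

Finally, (\ref{weakform}) holds for $(\theta_n,u_n)$ with datum
$\theta_0^n+c_n$. It passes to the limit by~(\ref{loggrowth}) and dominated
convergence. In particular $\theta(t)\to\theta_0$ in $\mathcal S'$ as
$t\to0$. Theorem~\ref{main} is proved. $\blacksquare$

\section{The space $\dot B^0_{\infty,\infty}$}\label{spaces}

\subsection{Definition}

Let $\chi$ be a smooth real radial function, equal to $1$ for $|\xi|\le1$
and to $0$ for $|\xi|\ge2$. We set
$$
P_r=\chi(rD)\,,\qquad\Delta_j=P_{2^{-j}}-P_{2^{1-j}}\,,\qquad
[f]_\sigma=\sup_{j\in\mathbb Z}2^{j\sigma}\|\Delta_jf\|_\infty\,.
$$
Thus $P_r$ is the convolution with $h_r=r^{-2}h(\cdot/r)$, where
$h\in\mathcal S$ is radial and has integral $1$. The symbol of $\Delta_j$ is
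supported in $2^{j-1}\le|\xi|\le2^{j+1}$.

A tempered distribution $f$ belongs to $\B=\dot B^0_{\infty,\infty}$ if
$$
\|f\|_\B=[f]_0<\infty\qquad\mbox{and}\qquad
\nabla f=\sum_{j\in\mathbb Z}\nabla\Delta_jf\ \mbox{ in }\mathcal S'\,.
$$
The second condition only forbids the addition of a non-constant polynomial.
The seminorm $\|\cdot\|_\B$ vanishes exactly on the constants.

\subsection{Data covered by the theorem}

Let $Y$ be a critical space and $f\in Y$. Following Meyer~\cite{mey}, test
the translates and dilates of $f$ against the kernels of $\Delta_0$ and
$\nabla P_1$, which have mean zero. This gives
$$
\|\Delta_jf\|_\infty+r\|\nabla P_rf\|_\infty\le C_Y\|f\|_Y
$$
for all $j$ and $r$. Hence $Y\subset\B$, and Theorem~\ref{main} applies to
every element of every critical space.

In particular it applies to any multiple of $\log|x|+a(x/|x|)$, with $a$
bounded. It also applies to
$$
\sum_{j\ge0}a_j\cos(2^je_j\cdot x)+\sum_{j<0}a_j\big(\cos(2^je_j\cdot x)-1\big)\,,
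$$
for any bounded sequence $(a_j)$ and any unit vectors $e_j$. Such a sum is
in general not locally integrable. On the other hand, the class in
Theorem~\ref{thab}~(ii) is not critical in our sense, and is not contained
in $\B$.

\subsection{Approximation by regular data}

Regular data are not dense in $\B$, but weak approximation is enough for our
purpose.

\begin{lemm}\label{lemapprox}
If $f\in\B$, there are $f_n\in H^\infty$ and $c_n\in\R$ such that
$\|f_n\|_\B\le C\|f\|_\B$ and $f_n+c_n\to f$ in $\mathcal S'$.
\end{lemm}

\textsc{Proof:} Let $\tilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1}$, so
that $\Delta_j\tilde\Delta_j=\Delta_j$. Put
$$
f_n=\sum_{|j|\le n}\Delta_j\big(\mathbf 1_{B(0,n)}\tilde\Delta_jf\big)\,,\qquad
c_n=\langle f-f_n,h\rangle\,.
$$
Then $f_n\in H^\infty$ and $\|f_n\|_\B\le C\|f\|_\B$. If $\Phi$ is a Schwartz
vector field, then $\sum_j\|\Delta_j\dv\Phi\|_1<\infty$. By dominated
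convergence, $\langle f_n,\dv\Phi\rangle\to\langle f,\dv\Phi\rangle$. Every
Schwartz function is the sum of a multiple of $h$ and of such a divergence,
and the lemma follows. $\blacksquare$

\section{Conclusion}

The Cauchy problem for $(SQG)$ with critical data now stands as follows.
\begin{itemize}
\item If $\theta_0\in H^\infty$, the solution is global and unique. Its norm
in $\dot B^0_{\infty,\infty}$ and the quantities
$t^k\|\nabla^k\theta(t)\|_\infty$, $k\ge1$, are bounded in terms of
$\|\theta_0\|_{\dot B^0_{\infty,\infty}}$ alone.
\item If $\theta_0$ lies in any critical space, there is a global classical
solution, and
$$
\sup_{t>0}\|\theta(t)\|_{\dot B^0_{\infty,\infty}}
\le C\big(1+\|\theta_0\|_{\dot B^0_{\infty,\infty}}\big)^4\,.
$$
\item We have not addressed the uniqueness of this solution, nor the
optimality of the exponent $4$.
\end{itemize}

\section{Appendix: two estimates at a maximum point}

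The first lemma is a form of the nonlocal maximum principles
of~\cite{cc,kis,cvi}.

\begin{lemm}\label{lemmax}
If $f\in H^\infty$ attains its maximum at $x_0$, then for every $r>0$
$$
|(I-P_r)f(x_0)|+|\Rp(I-P_r)f(x_0)|\le Cr\,\Lambda f(x_0)\,.
$$
\end{lemm}

\textsc{Proof:} By scaling we may take $r=1$. The function
$\eta(z)=f(x_0)-f(x_0-z)$ is nonnegative, and
$\int\eta(z)|z|^{-3}dz=2\pi\Lambda f(x_0)$. We have
$(I-P_1)f(x_0)=\int h\eta$ and $|h(z)|\le C|z|^{-3}$. This bounds the first
term.

The operator $\Rp(I-P_1)$ is the principal value convolution with an odd
kernel $k$. For $|z|\le1$, $k$ is the sum of the Riesz kernel and a bounded
function. For $|z|\ge1$ it decays rapidly, since the symbol is smooth of
order $0$. Thus $|k(z)|\le C|z|^{-3}$ for all $z\ne0$. By oddness
$\Rp(I-P_1)f(x_0)=-\int k\eta$, which bounds the second term.
$\blacksquare$

\bigskip

The second lemma combines the frequency-localized maximum principle
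of~\cite{wz} with a standard commutator estimate. We include the proof.

\begin{lemm}\label{lemblocks}
Let $\theta$ be a regular solution and $a_j(t)=\|\Delta_j\theta(t)\|_\infty$.
There is an absolute constant $c>0$ such that, for every $\sigma>0$ and
almost every $t$,
$$
a_j'+c\,2^ja_j\le C(\sigma)\,2^{-j\sigma}[\theta]_\sigma\,
\min\Big(\sum_{l\in\mathbb Z}2^la_l\,,\ 2^{j/2}[\theta]_{1/2}\Big)\,.
$$
\end{lemm}

\textsc{Proof:} The function $f=\Delta_j\theta$ solves
$$
\partial_tf+u\cdot\nabla f+\Lambda f=-[\Delta_j,u\cdot\nabla]\theta\,.
$$
The function $a_j$ is locally Lipschitz. Consider a time at which it is
differentiable, and a point $x_0$ where $|f|=a_j$. We may assume that
$f(x_0)=a_j$, the other sign being identical. Then $a_j'=\partial_tf(x_0)$
and $\nabla f(x_0)=0$. Since $P_{2^{2-j}}f=0$, Lemma~\ref{lemmax} gives
$\Lambda f(x_0)\ge c2^ja_j$. Hence
$$
a_j'+c2^ja_j\le\big\|[\Delta_j,u\cdot\nabla]\theta\big\|_\infty\,.
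$$
Write $u=u^\flat+u^\sharp$ and $\theta=\theta^\flat+\theta^\sharp$, where
$\flat$ denotes the image under $P_{2^{4-j}}$. The commutator equals
$$
[\Delta_j,u^\flat\cdot\nabla]\sum_{|k-j|\le2}\Delta_k\theta
+\Delta_j(u^\sharp\cdot\nabla\theta^\flat)
+\Delta_j\dv(u^\sharp\theta^\sharp)-u^\sharp\cdot\nabla\Delta_j\theta\,.
$$
By the mean value theorem, the first term is at most
$C\|\nabla u^\flat\|_\infty\sum_{|k-j|\le2}a_k$. We also have
$$
\|\nabla u^\flat\|_\infty+\|\nabla\theta^\flat\|_\infty\le C\sum_{l\le j-4}2^la_l\,,
\qquad
\|u^\sharp\|_\infty+\|\theta^\sharp\|_\infty\le C\sum_{k\ge j-3}a_k\,.
$$
Each of the four terms is therefore bounded by
$$
C\Big(\sum_{k\ge j-3}a_k\Big)\Big(\sum_{l\in\mathbb Z}2^{\min(l,j)}a_l\Big)\,.
$$
The first factor is at most $C(\sigma)2^{-j\sigma}[\theta]_\sigma$. The
second is at most $\sum_l2^la_l$, and also at most $C2^{j/2}[\theta]_{1/2}$.
$\blacksquare$

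\end{document}
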